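\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\step#1#2{\par\medskip\noindent{\underline{\it Step~#1.}}\emph{ #2}\par\noindent}
\def\proofof#1{\begin{proof}[Proof (of~#1)]}
\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\F{\mathcal F}
\def\LL{\mathcal L}
\def\zb{{\bar z}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\title[Sharp approximation of bi-Lipschitz homeomorphisms]{On the sharp approximation of planar bi-Lipschitz homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We ask how much the constant of a planar $L$-biLipschitz homeomorphism must grow when the map is approximated by diffeomorphisms, or by piecewise affine homeomorphisms. Daneri and Pratelli obtained the constants $CL^{28/3}$ and $CL^4$, while for curves Pratelli and Radici obtained $L+\eps$. We prove that $L+\eps$ can be reached in dimension two as well, on every bounded open set, keeping the boundary values and approximating both the map and its inverse in $W^{1,p}$. This is optimal. For homeomorphisms of the whole plane we find smooth approximations with constant exactly $L$.
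\end{abstract}

\maketitle

\section{Introduction}

Convolution does not preserve injectivity. For this reason, the problem of Ball and Evans of approximating an elastic deformation by diffeomorphisms, or by piecewise affine homeomorphisms, is delicate already in the plane; see~\cite{Ball} for the problem and~\cite{IKO,HP} for planar Sobolev homeomorphisms. For a bi-Lipschitz deformation there is a further requirement. Its constant bounds the stretching and the compression of the material, and one would like the approximations to respect the same bounds. Convolution respects the first bound and, in general, destroys the second.

Daneri and Pratelli~\cite{DP} proved that a planar $L$-biLipschitz map can be approximated, together with its inverse, by $CL^4$-biLipschitz piecewise affine maps and by $CL^{28/3}$-biLipschitz diffeomorphisms. They approximate the map on a grid and then fill the squares by the extension theorem of~\cite{DP2}; the smooth version also uses~\cite{MP}. Kovalev~\cite{K} later made the extension theorem linear in $L$, with a large multiplicative constant. For curves, instead, the optimal result is known: Pratelli and Radici~\cite{PR} showed that the approximations can be taken $(L+\eps)$-biLipschitz. To our knowledge, it has remained open whether the same is true for maps of planar domains. We show that it is.

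\begin{definition}
A map $f:X\subseteq\R^2\to\R^2$ is \emph{$L$-biLipschitz} if
\[
L^{-1}|z-y|\leq |f(z)-f(y)|\leq L|z-y| \qquad \forall\, z,\,y\in X\,.
\]
A map on an open set is \emph{countably piecewise affine} if it is affine on each triangle of a locally finite triangulation of that set.
\end{definition}

\begin{theorem}\label{main}
Let $\Omega\subseteq\R^2$ be bounded and open, let $f:\Omega\to\R^2$ be $L$-biLipschitz, and put $\Delta=f(\Omega)$. For every $\eps>0$ and $1\leq p<\infty$ there is an $(L+\eps)$-biLipschitz homeomorphism $f_\eps:\Omega\to\Delta$ such that $f_\eps=f$ on $\partial\Omega$ and
\begin{equation}\label{claim}
\|f_\eps-f\|_{L^\infty}+\|f_\eps^{-1}-f^{-1}\|_{L^\infty}+\|Df_\eps-Df\|_{L^p}+\|Df_\eps^{-1}-Df^{-1}\|_{L^p}\leq\eps\,.
\end{equation}
One can choose $f_\eps$ to be a smooth diffeomorphism, or to be countably piecewise affine.
\end{theorem}

For $L>1$ the constant $L+\eps$ cannot be replaced by $L$. Indeed, take $f(x_1,x_2)=(Lx_1,g(x_2))$ on the unit square, where $1/L\leq g'\leq L$ and $g$ is not ${\rm C}^1$ on any interval. Looking at the horizontal segments, one sees that $f$ is the only $L$-Lipschitz map with its boundary values.

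Our proof uses Lebesgue points, as in~\cite{PR}. There, the curve is treated first near the Lebesgue points of its derivative, where it is almost linear. On what remains it is \emph{shortened} rather than averaged, because shortening can be made compatible with the inverse Lipschitz inequality. Our main tool, which resembles the curve shortening flow $\gamma_t=\gamma_{xx}/|\gamma_x|^2$, is the equation
\begin{equation}\label{flow}
u_t=\frac{u_{z\zb}}{|u_z|^2}\,.
\end{equation}
This equation is due to Andrews and Carapetis, see~\cite{C}. They proved that, for smooth diffeomorphisms of flat tori, it has global solutions and preserves the bounds on the singular values. This does not yet give Theorem~\ref{main}, since smooth initial data with the right constant are exactly what we are looking for. We start the flow from the approximations of~\cite{DP}, which have a much worse constant, and we show that in the limit the right constant is recovered. This is first seen at the Lebesgue points, and then carried to all the other points by an extremal argument.

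The paper is organized as follows. The two ingredients are in Section~\ref{sect2}, where we construct the flow for bi-Lipschitz data, and in Section~\ref{sect3}, where we recover the constant. In Section~\ref{sect4} we combine them to prove Theorem~\ref{main}. Section~\ref{sect5} deals with maps of the whole plane, for which nothing is lost in the constant (Theorem~\ref{main2}).

\subsection{Notation}
We identify $\R^2$ with $\mathbb C$, and write $B(z,r)$ for open disks and $B_r=B(0,r)$. The symbol $D$ always denotes derivatives in space. For a map $u$ we put
\[
P=|u_z|\,,\qquad Q=|u_\zb|\,,\qquad \sigma^\pm=P\pm Q\,.
\]
Where $\det Du>0$, the numbers $\sigma^\pm$ are the singular values of $Du$. By Hadamard's theorem, a smooth map $u:\R^2\to\R^2$ is an orientation-preserving $M$-biLipschitz diffeomorphism if and only if
\begin{equation}\label{bounds}
1/M\leq\sigma^-\leq\sigma^+\leq M\,.
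\end{equation}
We call $u$ \emph{periodic} if $u(z)-z$ is periodic with respect to some square lattice. A \emph{solution} is a smooth map on $\R^2\times I$, with $I$ an interval, which satisfies $\sigma^->0$ and~\eqref{flow}. Given a solution, we write
\[
\log u_z=w=\rho+i\theta\,,\qquad \LL=P^2\partial_t-\partial_z\partial_\zb\,,
\]
for a continuous branch of the logarithm. Thus $\LL u=0$, and under~\eqref{bounds} the operator $\LL$ is uniformly parabolic.

\section{The ``shortening flow''\label{sect2}}

In this section we solve~\eqref{flow} for bi-Lipschitz initial data, without caring about the value of the constant. The result is the following.

\begin{prop}\label{exist}
For every $M\geq 1$ there is a family $\F_M$ of continuous maps $U:\R^2\times[0,\infty)\to\R^2$ with these properties.
\begin{enumerate}
\item[(i)] For $t>0$, every $U\in\F_M$ is a solution satisfying~\eqref{bounds} and
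\begin{equation}\label{est}
|D^kU|\leq C_k\,t^{(1-k)/2}\quad (k\geq 2)\,,\qquad |U_t|\leq C\,t^{-1/2}\,,
\end{equation}
with constants depending only on $M$ and $k$. In particular, for $s,\,t\geq 0$,
\begin{equation}\label{time}
|U(z,t)-U(z,s)|\leq 2C\,\big|\sqrt t-\sqrt s\,\big|\,.
\end{equation}
\item[(ii)] If $U\in\F_M$, $r>0$ and $z_0,\,b\in\R^2$, then $(U(z_0+rz,r^2t)-b)/r$ belongs to $\F_M$. Every sequence in $\F_M$ which is bounded at $(0,0)$ has a subsequence converging to an element of $\F_M$, locally uniformly and, for $t>0$, with all derivatives.
\item[(iii)] For every $L$ there is $M=M(L)$ such that, if $f$ is orientation-preserving and $L$-biLipschitz on $B(z_0,4L^2r)$, then some $U\in\F_M$ satisfies $U(\cdot,0)=f$ on $B(z_0,r)$.
\end{enumerate}
\end{prop}

The first three lemmas concern smooth solutions and are in substance contained in the work of Andrews and Carapetis. We prove them in the precise form needed later. For a continuous function $v$, we write $\LL v\leq 0$ if $\LL\phi\leq 0$ at every point where a smooth function $\phi$ touches $v$ from above, and symmetrically for $\LL v\geq 0$. The weak and the strong maximum principle hold for such functions, since their proofs only use comparison with smooth barriers.

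\begin{lemma}\label{ident}
Every solution satisfies
\begin{gather}
\LL\theta=0\,,\qquad \LL\rho=-|w_\zb|^2\,,\qquad \LL P=-P\big(|w_\zb|^2+|\rho_z|^2\big)\,,\label{idw}\\
\LL\log\sigma^+\leq 0\,,\qquad \LL\log\sigma^-\geq 0\,.\label{idsigma}
\end{gather}
\end{lemma}
\begin{proof}
Differentiating $u_t=e^{-2\rho}u_{z\zb}$, we get
\begin{equation}\label{first}
\LL u_z=-2\rho_z\,u_{z\zb}\,,\qquad \LL u_\zb=-2\rho_\zb\,u_{z\zb}\,.
\end{equation}
We use the chain rule $\LL\Phi(v)=\Phi'(v)\LL v-\Phi''(v)v_zv_\zb$. Since $u_{z\zb}=u_zw_\zb$ and $2\rho_z=w_z+\overline{w_\zb}$, it gives
\[
\LL w=w_\zb(w_z-2\rho_z)=-|w_\zb|^2\,.
\]
This proves the first two identities in~\eqref{idw}, and the third follows from $P=e^\rho$.

Near a point where $Q\neq 0$, write $u_\zb=Qe^{i\beta}$ and put
\[
X=e^{-i\beta}u_{z\zb}=Q_z+iQ\beta_z\,,
\]
so that $|X|=P|w_\zb|$. Since $\Re(e^{-i\beta}\LL u_\zb)=\LL Q+Q|\beta_z|^2$, from~\eqref{idw} and~\eqref{first} we obtain
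\[
\LL P=-\frac{|X|^2+|P_z|^2}P\,,\qquad
\LL Q=-\frac{|Q_z-X|^2}Q-\frac{2\Re\big(\overline{P_z}X\big)}P\,.
\]
Therefore
\[
\LL\sigma^\pm=-\frac{|P_z\pm X|^2}P\mp\frac{|Q_z-X|^2}Q\,.
\]
Now $\sigma^+_z=(P_z+X)+(Q_z-X)$ and $P_z-X=\sigma^-_z+(Q_z-X)$. Hence the Cauchy--Schwarz inequality gives
\[
\frac{|\sigma^+_z|^2}{P+Q}\leq\frac{|P_z+X|^2}P+\frac{|Q_z-X|^2}Q\,,\qquad
\frac{|P_z-X|^2}P\leq\frac{|\sigma^-_z|^2}{P-Q}+\frac{|Q_z-X|^2}Q\,.
\]
That is, $\LL\sigma^+\leq-|\sigma^+_z|^2/\sigma^+$ and $\LL\sigma^-\geq-|\sigma^-_z|^2/\sigma^-$. By the chain rule, this is~\eqref{idsigma}.

Finally, consider a point $(z_0,t_0)$ where $Q=0$. If $\phi$ touches $\log\sigma^+$ from above there, then it also touches $\rho$ from above, so $\LL\phi\leq\LL\rho\leq 0$. If $\phi$ touches $\log\sigma^-$ from below, then it also touches $\rho$ from below, so $\LL\phi\geq-|w_\zb|^2$. In this case $|u_\zb|\leq P-e^\phi=O(|z-z_0|^2)$ at time $t_0$. Thus $u_{z\zb}$, and with it $w_\zb$, vanishes at the point.
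\end{proof}

For the next lemma we recall the weak Harnack inequality of Krylov and Safonov (\cite{KS}, \cite[Chapter~VII]{Lie}). Put
\[
K_r^-=B_r\times(-3r^2,-2r^2)\,,\qquad K_r^+=B_r\times(-r^2,0]\,.
\]
If $1/M\leq P\leq M$, and $v\geq 0$ is smooth with $\LL v\geq 0$ on $\R^2\times(-\infty,0]$, then
\begin{equation}\label{harnack}
\bigg(\frac 1{|K_r^-|}\int_{K_r^-}v^s\bigg)^{1/s}\leq C\inf_{K_r^+}v\qquad\forall\,r>0\,,
\end{equation}
where $s>0$ and $C$ depend only on $M$. By the resulting decay of the oscillation, bounded solutions of $\LL v=0$ on $\R^2\times(-\infty,0]$ are constant.

\begin{lemma}\label{liouville}
A solution on $\R^2\times(-\infty,0]$ which satisfies~\eqref{bounds} has $D^2u\equiv 0$.
\end{lemma}
\begin{proof}
Put $E=|w_\zb|^2+|\rho_z|^2$. Since $i\theta_\zb=w_\zb-\rho_\zb$, we have $|\theta_z|^2\leq 2E$. Let $a=\pm1/(4M)$ and $v=e^{a\theta}(2M-P)$. By~\eqref{idw},
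\[\begin{split}
e^{-a\theta}\LL v&=PE-a^2(2M-P)|\theta_z|^2+2aP\Re(\theta_z\rho_\zb)\\
&\geq E\big(P-4Ma^2-3|a|P\big)\geq 0\,.
\end{split}\]
Moreover $Me^{a\theta}\leq v\leq 2Me^{a\theta}$. By~\eqref{harnack} and Chebyshev's inequality, there is $C'=C'(M)$ such that each of the inequalities
\[
\theta\leq\inf_{K_r^+}\theta+C'\,,\qquad \theta\geq\sup_{K_r^+}\theta-C'
\]
holds on at least two thirds of $K_r^-$. Hence both hold at some point, and the oscillation of $\theta$ on $K_r^+$ is at most $2C'$. As $r$ is arbitrary, $\theta$ is bounded. Since $\LL\theta=0$, it is constant.

Then $w_\zb=\rho_\zb$, and~\eqref{idw} gives $\LL e^{-\rho}=0$. So the bounded function $e^{-\rho}$ is constant too. We have proved that $u_z$ is constant. Consequently, at each time $u_\zb$ is a bounded antiholomorphic function, hence it does not depend on $z$.
\end{proof}

\begin{lemma}\label{periodic}
Let $u_0$ be smooth and periodic, and satisfy~\eqref{bounds}. Then there is a periodic solution on $\R^2\times[0,\infty)$ with initial datum $u_0$, which satisfies~\eqref{bounds} and~\eqref{est}.
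\end{lemma}
\begin{proof}
The equation is a quasilinear parabolic system for $u(z,t)-z$ on a torus, with scalar principal part. By the standard short time theory~\cite[Chapter~15]{T}, there is a periodic solution on a maximal interval $[0,T)$. By~\eqref{idsigma} and the maximum principle, it satisfies~\eqref{bounds}.

Observe that, under~\eqref{bounds}, a bound for $D^2u$ in a parabolic cylinder gives interior bounds for all the higher derivatives. Indeed, $u_t$ is then bounded. By interpolation $Du$, hence also the coefficient $|u_z|^{-2}$, is H\"older continuous in space and time. One can then iterate the Schauder estimates~\cite[Chapter~IV]{Lie}. By scaling, it is therefore enough to prove that $\sqrt t\,|D^2u|\leq C(M)$ for $t<T$: this implies~\eqref{est}, and then $T=\infty$.

If this fails, there are periodic solutions $u_j$ satisfying~\eqref{bounds} on compact time intervals $[0,T_j]$, for which $N_j=\max\sqrt t\,|D^2u_j|\to\infty$. Let the maximum be attained at $(z_j,t_j)$, put $\lambda_j=N_j/\sqrt{t_j}$, and define
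\[
v_j(z,t)=\lambda_j\Big(u_j\big(z_j+z/\lambda_j,\,t_j+t/\lambda_j^2\big)-u_j(z_j,t_j)\Big)\,.
\]
These are solutions on $\R^2\times[-N_j^2/2,0]$ satisfying~\eqref{bounds}, with $|D^2v_j|\leq\sqrt 2$ and $|D^2v_j(0,0)|=1$. By the above observation, a subsequence converges smoothly to a solution on $\R^2\times(-\infty,0]$ with $|D^2v(0,0)|=1$. This contradicts Lemma~\ref{liouville}.
\end{proof}

It remains to prepare the initial data. We use two results of Daneri and Pratelli, in which the value of the constants is irrelevant for us.
\begin{enumerate}
\item[(E)] An $N$-biLipschitz map of the boundary of a square into $\R^2$ has a $CN^4$-biLipschitz extension to the square~\cite{DP2}.
\item[(A)] Let $F$ be an orientation-preserving $N$-biLipschitz map on a square $S$, piecewise affine on $\partial S$. Then $F$ is a uniform limit of finitely piecewise affine $C(S)N^4$-biLipschitz maps which agree with $F$ on $\partial S$~\cite{DP}.
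\end{enumerate}

\begin{lemma}\label{data}
Let $f$ be orientation-preserving and $L$-biLipschitz on $B_{4L^2}$, with $f(0)=0$. Then there are smooth periodic maps, satisfying~\eqref{bounds} for some $M=M(L)$, which converge to $f$ uniformly on $B_1$.
\end{lemma}
\begin{proof}
Here $C$ denotes constants depending only on $L$, and $R=4L^2$. Both steps are known in more general forms, see~\cite{TV} and~\cite{MP} respectively.

\step{I}{A $C$-biLipschitz map $F$, equal to $f$ on $B_1$ and to the identity outside $B_R$.}
Let $s_\pm$ be the smallest $s>0$ with $|f(\pm s)|=2L$. Then $2\leq s_\pm\leq 2L^2$, and the two points $f(\pm s_\pm)$ have distance at least $4/L$. Hence there is a $C$-biLipschitz map $\Phi$ of the annulus $\{2L\leq|z|\leq R\}$ onto itself which preserves $|z|$, fixes the outer circle, and sends $\pm 2L$ to $f(\pm s_\pm)$. To find it, interpolate linearly in the radius between a piecewise linear map of the angle and the identity.

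Put $F=f$ on $X_1=\overline{B_1}\cup[-s_-,s_+]$, and $F(z)=z$ for $|z|\geq R$. On $[s_+,R]$ and $[-R,-s_-]$, let $F$ be the increasing affine map onto $[2L,R]$ and $[-R,-2L]$ respectively, followed by $\Phi$. On the set $X$ where it is now defined, $F$ is $C$-Lipschitz, and it is $C$-biLipschitz on $X_1$ and on $X\setminus X_1$. Take $z\in X_1$ and $y\in X\setminus X_1$, and let $\zeta\in\{s_+,-s_-\}$ be closest to $y$. Then
\[
|F(y)-F(z)|\geq|F(y)|-2L\geq\frac{|y-\zeta|}C\,,\qquad
|F(y)-F(z)|\geq\frac{|z-\zeta|}L-C|y-\zeta|\,.
\]
Together, these inequalities show that $F$ is $C$-biLipschitz on $X$.

The complement of $X$ consists of two half-rings, each $C$-biLipschitz equivalent to a square, and we extend $F$ to them by~(E). The images of their boundaries are positively oriented Jordan curves. Since $f$ preserves the orientation, the winding numbers of these curves add up to the characteristic function of $B_R\setminus f(\overline{B_1})$. So $F$ is a homeomorphism of $\R^2$. Following segments in the domain and in the target, we see that it is $C$-biLipschitz.

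\step{II}{Smoothing.}
By~(A) on $S=[-R,R]^2$, the map $F$ is a uniform limit of finitely piecewise affine $C$-biLipschitz maps $v$ which are the identity outside $S$. Consider a vertex of one of them. Up to translations, near the vertex
\[
v(re^{i\alpha})=re^{i\alpha+G(\alpha)}\,,
\]
where $G$ is complex-valued, $2\pi$-periodic and piecewise smooth. Since $|v|/r=e^{\Re G}$ and $\det Dv=e^{2\Re G}(1+\Im G')$, for a suitable branch we have $|G|+|G'|\leq C$ and $1+\Im G'\geq 1/C$. Replace $G(\alpha)$ by $\chi(\log r)G(\alpha)$, where $\chi$ is smooth, takes values in $[0,1]$, vanishes near $-\infty$, and equals $1$ for $r$ larger than an arbitrarily small radius. We can also take $|\chi'|$ as small as we wish. The Jacobian becomes
\[
e^{2\chi\Re G}\big(1+\chi\Im G'+O(|\chi'|)\big)\,.
\]
After doing this at each vertex, we have a Lipschitz map $\tilde v$, as close to $v$ as we like, with $|D\tilde v|\leq C$ and $\det D\tilde v\geq 1/C$.

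Near every point, $\tilde v$ is ${\rm C}^1$ on each closed side of a line. The two one-sided differentials at a point of the line differ by a matrix of rank at most one, so the determinant is affine on the segment joining them. By compactness, the convolution of $\tilde v$ with a sufficiently concentrated even mollifier has differential bounded by $C$ and Jacobian at least $1/(2C)$. Thus it satisfies~\eqref{bounds} with $M=M(L)$. It is the identity outside $2S$, so its restriction to $3S$ extends to a smooth periodic map.
\end{proof}

\proofof{Proposition~\ref{exist}}
Let $\F_M$ be the closure, for the locally uniform convergence on $\R^2\times[0,\infty)$, of the set of smooth periodic solutions on $\R^2\times[0,\infty)$ satisfying~\eqref{bounds} and~\eqref{est}, with the constants of Lemma~\ref{periodic} and with arbitrary periods. This set is invariant under the rescalings in~(ii), and it is equicontinuous by~\eqref{bounds} and~\eqref{time}. Hence (i) and~(ii) follow from~\eqref{est} and the Ascoli--Arzel\`a theorem.

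For~(iii), by rescaling we can assume $z_0=f(z_0)=0$ and $r=1$. We apply Lemma~\ref{periodic} to the maps of Lemma~\ref{data}, and we pass to the limit by~(ii).
\end{proof}

\section{The ``Lebesgue points'' and the other ones\label{sect3}}

The constant $M(L)$ found above is far larger than $L$. We now show that the flow remembers only the constant of its initial datum.

\begin{prop}\label{sharp}
Let $U\in\F_M$, and assume that $U(\cdot,0)$ is $L$-biLipschitz on an open set $A$. For every compact $E\subseteq A$ and every $\eps>0$ there is $t_0>0$ such that
\[
\frac 1{L+\eps}\leq\sigma^-\leq\sigma^+\leq L+\eps\qquad\hbox{on $E\times(0,t_0]$}\,.
\]
\end{prop}

We start from the points where the datum is almost linear. All we need about a Lebesgue point of the gradient of a Lipschitz map is that the map is differentiable there.

\begin{lemma}\label{Lebesgue}
Let $U\in\F_M$ and $f=U(\cdot,0)$. If $f$ is differentiable at $z_0$, then $DU(z_0,t)\to Df(z_0)$ as $t\to 0$. If $f$ is ${\rm C}^1$ near $z_0$, then $DU(z,t)\to Df(z_0)$ as $(z,t)\to(z_0,0)$.
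\end{lemma}
\begin{proof}
Assume first that $f$ is linear. Then each component $V$ of $U-f$ solves $\LL V=0$, and $|V|\leq 2C\sqrt t$ by~\eqref{time}. Since
\[
\LL\big(|z|^2+M^2t\big)=M^2P^2-1\geq 0\,,
\]
the maximum principle gives $|V|\leq\delta(|z|^2+M^2t)$ for every $\delta>0$. Hence $U(\cdot,t)=f$ for all $t$.

In general, let $r_j\to 0$, with $z_j=z_0$ in the first case and $z_j\to z_0$ in the second. Define
\begin{equation}\label{blow}
U_j(z,t)=\frac{U(z_j+r_jz,\,r_j^2t)-U(z_j,0)}{r_j}\,.
\end{equation}
In both cases $U_j(\cdot,0)$ converges to the linear map $Df(z_0)$. By Proposition~\ref{exist}(ii) and the first part of the proof, $U_j$ converges to the same map, smoothly for $t>0$. In particular, $DU(z_j,r_j^2)=DU_j(0,1)\to Df(z_0)$.
\end{proof}

This information concerns only almost every point, and it is not uniform, so it is not enough to apply the weak maximum principle. We apply the strong one to an extremal flow instead.

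\begin{lemma}\label{extremal}
Let $U\in\F_M$, and assume that $U(\cdot,0)$ is $L$-biLipschitz on $\R^2$. Then $1/L\leq\sigma^-\leq\sigma^+\leq L$ for all $t>0$.
\end{lemma}
\begin{proof}
Let $\mathcal G$ be the set of all the elements of $\F_M$ whose initial datum is $L$-biLipschitz on $\R^2$. Let $\Lambda\leq M$ be the supremum of $\sigma^+$ over all maps in $\mathcal G$ and all points of $\R^2\times(0,\infty)$. The set $\mathcal G$ is closed, and it is invariant under the rescalings~\eqref{blow}, which move any given point to $(0,1)$. So, by Proposition~\ref{exist}(ii), there is $W\in\mathcal G$ for which $\sigma^+(0,1)=\Lambda$.

For this map, $\log\sigma^+$ has an interior maximum. By~\eqref{idsigma} and the strong maximum principle,
\[
\sigma^+\equiv\Lambda\qquad\hbox{on $\R^2\times(0,1]$}\,.
\]
By Rademacher's theorem, $g=W(\cdot,0)$ is differentiable at some point $z_0$. Lemma~\ref{Lebesgue} then shows that $\Lambda$ is the largest singular value of $Dg(z_0)$. Hence $\Lambda\leq L$.

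In the same way, the infimum of $\sigma^-$ over $\mathcal G$, which is at least $1/M$, is attained at $(0,1)$ by some map. For that map $\sigma^-$ is constant on $\R^2\times(0,1]$, because $\LL\log\sigma^-\geq 0$. The constant is the smallest singular value of the differential of an $L$-biLipschitz map, so it is at least $1/L$.
\end{proof}

\proofof{Proposition~\ref{sharp}}
Suppose that one of the inequalities fails at points $(z_j,r_j^2)$, with $z_j\in E$ and $r_j\to 0$. A subsequence of the maps~\eqref{blow} converges to some $W\in\F_M$. Since ${\rm dist}(z_j,\R^2\setminus A)/r_j\to\infty$, the map $W(\cdot,0)$ is $L$-biLipschitz on the whole plane. However, at $(0,1)$ the map $W$ has either $\sigma^+\geq L+\eps$ or $\sigma^-\leq 1/(L+\eps)$. This contradicts Lemma~\ref{extremal}.
\end{proof}

\section{Proof of Theorem~\ref{main}\label{sect4}}

We now combine Propositions~\ref{exist} and~\ref{sharp}. Inside a disk we let the map flow for a time which depends on the point and vanishes on the boundary; then we repeat this on a family of disks covering $\Omega$.

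\proofof{Theorem~\ref{main}}
Call a disk $B(z_0,r)$ \emph{admissible} if $B(z_0,8(L+1)^2r)\subseteq\Omega$. The proof has four steps.

\step{I}{Smoothing in one disk.}
Let $g:\Omega\to\R^2$ be $L'$-biLipschitz with $L'\leq L+1$, let $B=B(z_0,r)$ be admissible, and let $\xi>0$. We claim that there is an $(L'+\xi)$-biLipschitz map $\tilde g:\Omega\to\R^2$ which equals $g$ outside $B$, is smooth in $B$, is ${\rm C}^1$ on every open set where $g$ is ${\rm C}^1$, and satisfies
\begin{equation}\label{small}
\|\tilde g-g\|_{L^\infty}+\|D\tilde g-Dg\|_{L^p}\leq\xi\,.
\end{equation}
Up to a reflection, $g$ preserves the orientation on $B(z_0,8(L+1)^2r)$. By Proposition~\ref{exist}(iii), there is $U\in\F_M$ with $U(\cdot,0)=g$ on $2B$. Fix a smooth function $m\geq 0$ on $\R^2$ which is positive exactly in $B$. For a small $\kappa>0$, put $\tau=\kappa^2m^2$ and
\[
\tilde g(z)=U\big(z,\tau(z)\big)\quad\hbox{for $z\in 2B$}\,,\qquad \tilde g=g\quad\hbox{elsewhere}\,.
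\]
Then $\tilde g=g$ outside $B$, and $\tilde g$ is smooth in $B$. In the rest of this step, $C$ does not depend on $\kappa$. By~\eqref{time}, $|\tilde g-g|\leq C\kappa$.

We check the bi-Lipschitz inequalities for two points $z,\,y$, and we can assume that $z\in B$. Put $d=r/(2M^2)$. If $|z-y|\geq d$, the difference quotients of $\tilde g$ and $g$ differ by at most $C\kappa/d$, which is enough for $\kappa$ small. Let then $|z-y|<d$ and $t=\tau(z)$. Since $U(\cdot,t)$ is an $M$-biLipschitz diffeomorphism of the plane, the segment $zy$ and the preimage of the segment joining $U(z,t)$ to $U(y,t)$ are both contained in the closure $E$ of $\frac32B$. So, by Proposition~\ref{sharp} with $A=2B$, for $\kappa$ small we have
\[
\frac{|z-y|}{L'+\xi/2}\leq|U(z,t)-U(y,t)|\leq(L'+\xi/2)\,|z-y|\,.
\]
On the other hand, by~\eqref{time},
\[
|U(y,t)-\tilde g(y)|\leq C\kappa\,|m(z)-m(y)|\leq C\kappa\,|z-y|\,.
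\]
Hence $\tilde g$ is $(L'+\xi)$-biLipschitz for $\kappa$ small.

Next, for $z\in B$, estimate~\eqref{est} gives
\begin{equation}\label{chain}
\big|D\tilde g(z)-DU(z,\tau(z))\big|\leq|U_t|\,|\nabla\tau|\leq C\kappa\,|\nabla m(z)|\,.
\end{equation}
By Lemma~\ref{Lebesgue}, $D\tilde g\to Dg$ almost everywhere as $\kappa\to 0$. So~\eqref{small} holds for $\kappa$ small, by dominated convergence.

Finally, let $g$ be ${\rm C}^1$ near some $\zeta\in\partial B$. Since $m$ and $\nabla m$ vanish at $\zeta$, by~\eqref{chain} and the second part of Lemma~\ref{Lebesgue} we have $D\tilde g(z)\to Dg(\zeta)$ as $B\ni z\to\zeta$. Thus, on any open set where $g$ is ${\rm C}^1$, the Lipschitz map $\tilde g$ has a continuous weak gradient. The claim is proved.

\step{II}{A ${\rm C}^1$ approximation.}
Fix $0<\delta<1$, and let $B^1,\,B^2,\dots$ be a locally finite cover of $\Omega$ by admissible disks. Starting from $f$, apply Step~I to $B^1,\,B^2,\dots$ in turn, with $\xi=2^{-j}\delta$ for the $j$-th disk. On each compact subset of $\Omega$ the resulting sequence is eventually constant. Its limit $g$ is ${\rm C}^1$, because the $j$-th step makes the map smooth in $B^j$ and the later steps keep it ${\rm C}^1$. Moreover, $g$ is $(L+\delta)$-biLipschitz and
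\[
\|g-f\|_{L^\infty}+\|Dg-Df\|_{L^p}\leq\delta\,.
\]
Being a uniform limit of maps which equal $f$ near $\partial\Omega$, it equals $f$ on $\partial\Omega$.

\step{III}{Smooth and piecewise affine approximations.}
Since $g$ is ${\rm C}^1$, there is a smooth map $h$, as well as a countably piecewise affine one, such that
\[
|h(z)-g(z)|\leq\delta\,{\rm dist}(z,\partial\Omega)\,,\qquad |Dh-Dg|\leq\delta\quad\hbox{a.e. in $\Omega$}\,,
\]
in the operator norm. The first is obtained by mollifying with a partition of unity. The second is obtained by interpolating on a sufficiently fine locally finite triangulation with angles bounded from below. The map $h-g$, extended by $0$ outside $\Omega$, is $\delta$-Lipschitz on $\R^2$. Hence $h$ is $(L+\eps)$-biLipschitz for $\delta$ small, and $h=f$ on $\partial\Omega$. In the smooth case, the inverse Lipschitz inequality also shows that $h$ is a diffeomorphism onto its image.

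\step{IV}{The image and the inverse.}
The maps $h$ and $f$ are injective on $\overline\Omega$ and agree on $\partial\Omega$. So they have the same degree at each point outside $f(\partial\Omega)$. For an injective map this degree is nonzero exactly on the image of $\Omega$, hence $h(\Omega)=\Delta$.

Now let $\delta\to 0$. Then $h\to f$ uniformly and in $W^{1,p}$, and $\|h^{-1}-f^{-1}\|_{L^\infty}\leq L\|h-f\|_{L^\infty}\to 0$. Put $H=(Df)^{-1}\in L^\infty(\Omega)$. Since the maps $h$ are uniformly bi-Lipschitz,
\[
\|Dh^{-1}-Df^{-1}\|_{L^p}\leq C\|Dh-Df\|_{L^p}+\|H\circ h^{-1}-H\circ f^{-1}\|_{L^p}\,.
\]
The last term tends to $0$. Indeed, this is clear if $H$ is continuous with compact support, and it follows in general by density, because the compositions with $h^{-1}$ are uniformly bounded on $L^p$. Therefore $f_\eps=h$ satisfies~\eqref{claim} for $\delta$ small.
\end{proof}

\section{Generalization to $\R^2$\label{sect5}}

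On the whole plane there are no boundary values to be kept, and the flow can run for the same time everywhere. We obtain approximations with the usual estimates of a convolution, which preserve both the bi-Lipschitz inequalities exactly.

\begin{theorem}\label{main2}
Let $f:\R^2\to\R^2$ be $L$-biLipschitz. Then there are smooth $L$-biLipschitz diffeomorphisms $f_r:\R^2\to\R^2$, for $r>0$, such that
\[
\|f_r-f\|_{L^\infty}\leq Cr\,,\qquad \|D^kf_r\|_{L^\infty}\leq C_k\,r^{1-k}\quad(k\geq 2)\,,
\]
and $Df_r\to Df$ almost everywhere as $r\to 0$. The constants depend only on $L$ and $k$.
\end{theorem}
\begin{proof}
We can assume that $f$ preserves the orientation. By Proposition~\ref{exist}(iii), for every $j\in\mathbb N$ there is $U_j\in\F_M$ with $U_j(\cdot,0)=f$ on $B_j$, where $M=M(L)$ does not depend on $j$. A subsequence converges to some $U\in\F_M$ with $U(\cdot,0)=f$. Put $f_r=U(\cdot,r^2)$. By Lemma~\ref{extremal}, $f_r$ satisfies~\eqref{bounds} with $L$ in place of $M$, so it is an $L$-biLipschitz diffeomorphism. The estimates follow from~\eqref{est} and~\eqref{time}, and the convergence of the differentials from Lemma~\ref{Lebesgue}.
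\end{proof}

The bound on the second derivatives allows us to prescribe the triangulation in advance.

\begin{corollary}
Let $f:\R^2\to\R^2$ be $L$-biLipschitz, let $0<\eps<1$, and consider the triangulation of the plane by equilateral triangles of side $\ell$. There is an $(L+\eps)$-biLipschitz homeomorphism $g$ of $\R^2$, affine on each triangle, with $\|g-f\|_{L^\infty}\leq C(L)\,\ell/\eps$.
\end{corollary}
\begin{proof}
Let $g$ be the piecewise affine interpolation of $f_r$ at the vertices. Then $|g-f_r|\leq C\ell$, and $g-f_r$ is $(C\ell/r)$-Lipschitz. It suffices to take $r=C'\ell/\eps$ with $C'=C'(L)$ large.
\end{proof}

\end{document}
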